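\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{lem}[equation]{Lemma}
\newtheorem*{main*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\renewcommand{\S}{\operatorname{S}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\DeclareMathOperator{\spam}{span}

\begin{document}

\title[Positive curvature and discrete symmetry in dimension five]{Five dimensional cohomogeneity one manifolds with positive curvature and large discrete symmetry}
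\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}\noindent
The circle bundles $L^{a,b}$ over $\Sph^2\times\Sph^2$ with $ab\ne0$ have a cohomogeneity one action of $\S^3\times\S^1$ which preserves no metric of positive sectional curvature. We prove that every product of proper closed subgroups of the two factors, and hence every finite subgroup, does preserve such a metric. It follows that Rong's theorem on $T^2$ symmetry in dimension five has no discrete analogue, and that every spherical $3$-manifold group is the fundamental group of a positively curved $5$-manifold.
\end{abstract}

\bigskip

The known curvature obstructions for a cohomogeneity one $G$-manifold concern metrics invariant under all of $G$. This is true of the classification in positive curvature \cite{GWZ}, and of the obstructions to nonnegative curvature on the Brieskorn varieties \cite{GVWZ} and on the manifolds $E_{p,q}$ \cite{VZ}. One would like to know whether such obstructions persist when $G$ is replaced by a large finite subgroup.

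For torus actions they sometimes do. A closed simply connected positively curved $(2n+1)$-manifold with an effective isometric $T^{n+1}$ action is a sphere \cite{GS}. Fang and Rong \cite{FR} showed that, up to homeomorphism, the group $\S^1\times\Z_p^n$ suffices if $p$ is a large prime. In dimension five, Rong \cite{Ro} proved that $T^2$ symmetry already forces the manifold to be diffeomorphic to $\Sph^5$.

\smallskip

Following the work of Brendle and Hung on $\Sph^2\times\Sph^2$ \cite{BH}, Guo, Fang and Lu \cite{GFL} found a positively curved metric on $\Sph^2\times\Sph^3$. Ottenburger \cite{Ot} extended this to the circle bundles $L^{a,b}\to\Sph^2\times\Sph^2$ with Euler class $(a,b)$, $ab\neq0$. These are cohomogeneity one manifolds, with group diagram
\begin{gather*}
G=\S^3\times\S^1,\quad K_-=\{(e^{i\theta},e^{i(a+b)\theta})\},\quad K_+=\{(e^{j\theta},e^{i(a-b)\theta})\},\\
H=\{(1,1),(-1,(-1)^{a+b})\}.
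\end{gather*}
Their universal cover is $\Sph^2\times\Sph^3$, and they are simply connected when $\gcd(a,b)=1$, see \cite{WZ}. By Rong's theorem, no positively curved metric on $L^{a,b}$ is invariant under $G$, or even under a maximal torus of $G$. We prove that no finite subgroup detects this obstruction.

\begin{main*}
Let $ab\ne0$, and let $\Gamma_1\subset\S^3$ and $\Gamma_2\subset\S^1$ be proper closed subgroups. Then $L^{a,b}$ carries a $\Gamma_1\times\Gamma_2$ invariant metric of positive sectional curvature. In particular, every finite subgroup of $G$ preserves a positively curved metric.
\end{main*}

This has the following consequences.

\begin{cor*}\hfill
\begin{itemize}
\item[(a)] For every $m$, there is a positively curved metric on $\Sph^2\times\Sph^3$ with an effective isometric action of $\S^1\times\Z_m$, and hence of $\Z_m\times\Z_m$.
\item[(b)] The fundamental group of any closed positively curved $3$-manifold is also the fundamental group of a closed positively curved $5$-manifold covered by $\Sph^2\times\Sph^3$.
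\end{itemize}
\end{cor*}

Thus in dimension five the rank in the theorem of Fang and Rong cannot be lowered, although it can be for tori. Five dimensional spherical space forms have metacyclic fundamental groups \cite{Wo}, while (b) includes the binary icosahedral group and its products with cyclic groups of coprime order.

The result falls short of the main problems in the subject. It gives no new simply connected manifold of positive curvature, and it does not decide whether the Brieskorn varieties have non-invariant metrics of nonnegative curvature.

\smallskip

The proof starts from a $G$ invariant metric of nonnegative curvature, whose zero curvature planes are tangent to flat tori orthogonal to the circle fibers. We shrink the fibers and let the metric on the tori vary along them. The Gauss equation then produces a large positive second order term. This mechanism is due to \cite{GFL}. The use of Codazzi tensors, and of a second order correction governed by two moments, is due to \cite{Ot}. We reprove these steps in the form we need.

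The new problem is to make the variation equivariant. The average of the variation over a torus has to be a Funk type transform of data on each of the two singular orbits. Invariance under a large group $\Gamma_2$ forces a high frequency along the fibers, and at such a frequency these transforms miss all spherical harmonics of low degree. On the other hand, the average is not allowed to vanish anywhere. We meet both requirements with a rapidly oscillating invariant function of modulus close to one.

\bigskip

\section{Preliminaries}

\bigskip

We regard $\S^3$ as the group of unit quaternions, with Lie algebra $\operatorname{Im}\QH\supset\Sph^2$. Fix $a,b$ with $ab\neq0$, and let $L=L^{a,b}$ be the quotient of $\S^3\times\S^3\times\S^1$ by the $T^2$ action
$$(p_1,p_2,z)\mapsto(p_1e^{i\theta_1},\,p_2e^{i\theta_2},\,ze^{i(a\theta_1+b\theta_2)}).$$
The projection to $\Sph^2\times\Sph^2$ is $(x,y)=(p_1i\bar p_1,p_2i\bar p_2)$. The group $G$ acts by $(u,\zeta)[p_1,p_2,z]=[up_1,up_2,\zeta z]$. We denote by $V$ the action field of its circle factor.

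The curve
$$c(t)=[e^{kt/2},e^{-kt/2},1],\qquad t\in J=[t_-,t_+]=[0,\pi/2],$$
meets every orbit once. Its isotropy group is $K_\pm$ at $t_\pm$ and $H$ in between. Thus $(\gamma,t)\mapsto\gamma c(t)$ maps $G\times J$ onto $L$, and identifies $G/H\times(t_-,t_+)$ with the regular part.

Let $\partial_s$ be the left invariant vector field on $G$ with flow $(u,z)\mapsto(ue^{ks/2},z)$. The integral surfaces of $\partial_s,\partial_t$ are mapped into the tori
$$F_\gamma(s,t)=\gamma\,[e^{k(s+t)/2},e^{k(s-t)/2},1],\qquad \gamma\in G,\quad (s,t)\in\R^2 .$$
A symmetric tensor $h$ on $L$ defines three functions on $G\times J$, which we call its components:
$$h_{11}=h(\partial_s,\partial_s),\qquad h_{12}=h(\partial_s,\partial_t),\qquad h_{22}=h(\partial_t,\partial_t).$$
A dot will denote the Lie derivative along $V$. On components it is the derivative in the $\S^1$ factor of $G$.

For a function $f$ on $G$ or $G\times J$, let $\bar f$ be its average under the flow of $\partial_s$. If $\bar f=0$, let $If$ be the unique function with $\partial_sIf=f$ and $\overline{If}=0$. These operations commute with left translations.

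\smallskip

Next we describe the initial metric, which is a Cheeger deformation \cite{Ch} of a homogeneous metric, compare \cite{Mu,Ot}. For $A\in\operatorname{Im}\QH$, let $A^{(1)}$ and $A^{(2)}$ be the action fields on $L$ of left multiplication on $p_1$ and $p_2$. To a covector $\alpha$ we associate $\mu_r(\alpha)\in\operatorname{Im}\QH$ by $\ml\mu_r(\alpha),A\mr=\alpha(A^{(r)})$. Since $x^{(1)}+aV=y^{(2)}+bV=0$, we have
\begin{equation}\label{constraint}
\ml\mu_1(\alpha),x\mr=-a\,\alpha(V),\qquad \ml\mu_2(\alpha),y\mr=-b\,\alpha(V).
\end{equation}
We can therefore identify covectors with pairs $(\mu_1,\mu_2)$ such that $b\ml\mu_1,x\mr=a\ml\mu_2,y\mr$.

Give $\S^3\times\S^3\times\S^1\times\S^3$ the product of the unit round metrics. Let $g$ be the metric on $L$ for which $(p_1,p_2,z,u)\mapsto[\bar up_1,\bar up_2,z]$ is a Riemannian submersion. At $u=1$, the horizontal lift of the dual vector $\alpha^\sharp$ is $(\mu_1,\mu_2,\alpha(V),-\mu)$, where $\mu=\mu_1+\mu_2$. Hence
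$$|\alpha|^2=|\mu_1|^2+|\mu_2|^2+|\mu|^2+\alpha(V)^2,$$
and $g$ is $G$ invariant. By O'Neill's formula, $R(\alpha^\sharp,\beta^\sharp,\beta^\sharp,\alpha^\sharp)$ is bounded below by
$$\kappa(\alpha,\beta)=|\mu_1(\alpha)\times\mu_1(\beta)|^2+|\mu_2(\alpha)\times\mu_2(\beta)|^2+|\mu(\alpha)\times\mu(\beta)|^2 .$$

On any closed Riemannian manifold, we let $\cS$ be the bundle of orthonormal pairs of covectors, and $\cZ\subset\cS$ the set of pairs which span a plane of zero curvature. We let $\rho$ be the distance to $\cZ$ in a fixed Riemannian metric on $\cS$.

\begin{lem}\label{flats}
The metric $g$ on $L$ has the following properties.
\begin{itemize}
\item[(a)] The tori $F_\gamma$ are totally geodesic, flat and orthogonal to $V$, and $(s,t)$ are affine coordinates on them.
\item[(b)] The planes of zero curvature are exactly the images of $\partial_s\wedge\partial_t$ at the points of $G\times J$.
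\item[(c)] $\sec\ge c_0\rho^2$ for some $c_0>0$.
\end{itemize}
\end{lem}

\begin{proof}
For (a) it suffices to consider $F_1$. The involution $[p_1,p_2,z]\mapsto[kp_1\bar k,kp_2\bar k,\bar z]$ is an isometry which fixes $F_1$ pointwise. Along $F_1$ its differential fixes $k^{(1)},k^{(2)}$ and reverses $V$ and all $i^{(r)},j^{(r)}$. Thus $F_1$ is totally geodesic and orthogonal to $V$. The covectors $(k,0)$ and $(0,k)$ are dual to $2k^{(1)}+k^{(2)}$ and $k^{(1)}+2k^{(2)}$, and their inner products are constant. Since $\partial_s$ and $\partial_t$ are $\frac12(k^{(1)}\pm k^{(2)})$, this proves (a).

Suppose $\kappa$ vanishes on a plane of covectors. Then $\mu_1$ and $\mu_2$ have rank at most one on it, so it has a basis $(n_1,0),(0,n_2)$. By \eqref{constraint} and $ab\ne0$, both covectors annihilate $V$, and $n_1\perp x$, $n_2\perp y$. The last term of $\kappa$ shows that $n_1$ and $n_2$ are parallel. Thus the plane is spanned by $(n,0),(0,n)$ for a unit vector $n\perp x,y$.

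At an interior point $c(t)$ this forces $n=\pm k$. At $c(t_\pm)$ the group $K_\pm$ permutes the possible vectors $n$ transitively. Together with (a), this proves (b).

By compactness it suffices to prove (c) near a zero curvature plane with vector $n$. A nearby plane has a basis
$$\alpha=(n_1,w_2),\qquad \beta=(w_1,n_2),$$
where $w_r$ and $n_r-n$ are small and orthogonal to $n$. Since $|n_r\times w_r|\ge|w_r|$, the first two terms of $\kappa$ give $|w_r|\le\sqrt\kappa$. The third then gives $|n_1-n_2|=O(\sqrt\kappa)$. By \eqref{constraint}, $\ml n_1,x\mr$ and $\ml n_2,y\mr$ are $O(\sqrt\kappa)$ as well. After moving the base point by $O(\sqrt\kappa)$ we can therefore arrange $x,y\perp n_1$. There the covectors $(n_1,0),(0,n_1)$ span a plane of zero curvature. Hence $\rho=O(\sqrt\kappa)$.
\end{proof}

We will also need a sufficient condition for smoothness at the singular orbits.

\begin{lem}\label{smooth}
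Let $h_{11},h_{12},h_{22}$ be smooth $H$ invariant functions on $G\times J$. Assume that near each endpoint $t_\pm$
$$h_{11}=f_1+(t-t_\pm)\,\partial_sf_2+C(t-t_\pm)^2,\qquad h_{12}=f_2,\qquad h_{22}=0,$$
where $f_1,f_2$ are smooth functions on $G/K_\pm$ and $C$ is a constant. Then they are the components of a smooth symmetric tensor $h$ on $L$ with $h(V,\cdot)=0$. If the functions are invariant under a closed subgroup of $G$, then $h$ can be chosen invariant as well.
\end{lem}

\begin{proof}
Let $\fm=\spam\{j,k\}$, on which $K_-$ acts by conjugation. The map $(\gamma,\xi)\mapsto\gamma[e^{\xi/2},e^{-\xi/2},1]$ identifies a neighborhood of the zero section in $G\times_{K_-}\fm$ with a neighborhood of $G/K_-$. The point $c(t)$ corresponds to $\xi=tk$.

Write $\gamma=(u,z)$, and split $\bar u\,du$ into its components in $\R i$ and $\fm$. On $G\times\fm$ consider the $\fm$ valued one-forms
$$\omega=2(\bar u\,du)_\fm,\qquad D\xi=d\xi+[(\bar u\,du)_{\R i},\xi].$$
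They are $K_-$ equivariant, and vanish on $V$ and on the $K_-$ orbits. Let $\xi f$ be the derivative of $f$ along the left invariant field $\xi/2$. Then the quadratic form
$$(f_1+\xi f_2+C|\xi|^2)\,|\omega|^2+2f_2\,\ml\omega,D\xi\mr$$
descends to a smooth tensor near $G/K_-$. At $\xi=tk$ we have $\omega(\partial_s)=D\xi(\partial_t)=k$ and $\omega(\partial_t)=D\xi(\partial_s)=0$, so this tensor has the required components.

At $t_+$ the same formula applies, with $i$ and $j$ interchanged and with the map $(\gamma,\xi)\mapsto\gamma[e^{\xi/2}e^{k\pi/4},e^{-\xi/2}e^{-k\pi/4},1]$.

After subtracting these two tensors, cut off by functions of $t$, we may assume that the $h_{ij}$ vanish near $t_\pm$. On the regular part $\partial_s,\partial_t$ are independent and orthogonal to $V$, and we extend by zero on their orthogonal complement. The last claim follows by averaging.
\end{proof}

\bigskip

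\section{Deformations}

\bigskip

We begin with a criterion which holds in any dimension. For circle bundles over $\Sph^2\times\Sph^2$ it is the method of \cite{GFL} and \cite{Ot}.

For a symmetric tensor $q$ on a flat surface with affine coordinates $(s,t)$, set
$$\cL q=\partial_s\partial_tq_{12}-\tfrac12\partial_s^2q_{22}-\tfrac12\partial_t^2q_{11}.$$
A symmetric tensor $h$ on the surface is Codazzi if $\partial_th_{11}=\partial_sh_{12}$ and $\partial_th_{12}=\partial_sh_{22}$. In that case $\cL h=0$. Under a linear change of coordinates, $\cL q$ and $\det h$ are multiplied by the same positive factor.

\begin{lem}\label{criterion}
Let $(M,g)$ be a closed manifold with $\sec\ge c_0\rho^2$, $c_0>0$, and let $V$ be a Killing field without zeros. Assume that each plane of zero curvature is tangent to a totally geodesic flat surface orthogonal to $V$. Let $h,q$ be symmetric tensors with $h(V,\cdot)=q(V,\cdot)=0$ such that, on all of these surfaces,
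\begin{itemize}
\item[(a)] $h$ is Codazzi,
\item[(b)] $\cL q-\frac14\det\dot h>0$.
\end{itemize}
Let $g_\lambda$ be the metric with $|\alpha|^2_\lambda=|\alpha|^2+\lambda\,\alpha(V)^2$ on covectors. If $\lambda$ is large, then
$$g_{\lambda,\tau}=g_\lambda+\tau h+\tau^2\lambda\, q$$
has positive sectional curvature for all sufficiently small $\tau>0$.
\end{lem}

\begin{proof}
Set $\ell_0=g(V,V)$, $\vartheta=g(V,\cdot)/\ell_0$ and $\ell=(\ell_0^{-1}+\lambda)^{-1}$. We call $\ker\vartheta$ horizontal, and write $g=g^h+\ell_0\vartheta^2$. Then
$$g_{\lambda,\tau}=B+\ell\,\vartheta^2,\qquad B=g^h+\tau h+\tau^2\lambda\,q .$$

For $(\alpha,\beta)\in\cS$, the $g_\lambda$ dual vectors are
$$X=X_0+\ell^{-1}\alpha(V)V,\qquad Y=Y_0+\ell^{-1}\beta(V)V,$$
where $X_0,Y_0$ are horizontal and independent of $\lambda$. Every plane is spanned by such a pair. Keeping $X,Y$ fixed, we expand the curvature tensor of $g_{\lambda,\tau}$ as
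$$R(X,Y,Y,X)=k_0+\tau k_1+\tau^2k_2+O(\tau^3).$$
In what follows, $C$ denotes constants independent of $\lambda$, and $C_\lambda$ constants which may depend on it.

The metric $g_\lambda$ is the base of a Riemannian submersion from $(M\times\R,\,g+\lambda^{-1}dr^2)$. The horizontal lifts of $X,Y$ have $M$ components $\alpha^\sharp,\beta^\sharp$. O'Neill's formula therefore gives $k_0\ge c_0\rho^2$ for all $\lambda>0$.

\smallskip

To estimate $k_1$ and $k_2$, let $e_1,e_2,\dots$ be the horizontal lifts of coordinate fields on the local orbit space of $V$, and let $e_0=V$. Then $[e_0,e_i]=0$ and $[e_i,e_j]=-\Omega_{ij}V$, where $\Omega=d\vartheta$. Write $C_{ijk}=\ml\nabla_{e_i}e_j,e_k\mr$ and $S=\dot B+\ell\,\Omega$. For nonzero indices, the Koszul formula gives
\begin{gather*}
C_{ijk}=\tfrac12(e_iB_{jk}+e_jB_{ik}-e_kB_{ij}),\\
C_{i0j}=C_{0ij}=-C_{ij0}=\tfrac12S_{ij},\qquad C_{i00}=C_{0i0}=\tfrac12e_i\ell .
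\end{gather*}
Hence, summing over nonzero $m,n$,
\begin{align}
R_{ijkl}&=\cR_{ijkl}+\tfrac1{4\ell}(S_{ik}S_{jl}-S_{jk}S_{il})+\tfrac12\Omega_{ij}S_{kl},\label{hor}\\
R_{ijk0}&=-\tfrac12(e_iS_{jk}-e_jS_{ik})+\tfrac12B^{mn}(C_{ikm}S_{jn}-C_{jkm}S_{in})\label{mix}\\
&\qquad-\tfrac1{4\ell}(S_{ik}\,e_j\ell-S_{jk}\,e_i\ell)+\tfrac12\Omega_{ij}\,e_k\ell,\notag
\end{align}
where
$$\cR_{ijkl}=e_iC_{jkl}-e_jC_{ikl}+B^{mn}(C_{ikm}C_{jln}-C_{jkm}C_{iln}).$$
A prime will denote $\partial_\tau$ at $\tau=0$. At $\tau=0$ we have $S=\ell\Omega$ and $S'=\dot h$. Thus \eqref{hor} shows that the restriction of $R'$ to horizontal vectors is independent of $\lambda$.

Now let $(\alpha,\beta)\in\cZ$. Then $\alpha(V)=\beta(V)=0$, and $X_0,Y_0$ are tangent to one of the flat surfaces. Choose the coordinates so that $e_1,e_2$ are parallel fields along this surface extending $X_0,Y_0$. Along it, $\Omega_{12}=0$, and at $\tau=0$ we have $C_{ijm}=0$ for $i,j\le2$. From \eqref{hor} we obtain
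$$R'_{1221}=\cL h=0,\qquad k_2=\lambda\,\cL q-\tfrac1{4\ell}\det\dot h+B^{mn}(C'_{12m}C'_{21n}-C'_{22m}C'_{11n}).$$
Since $\ell^{-1}=\lambda+\ell_0^{-1}$, the difference $k_2-\lambda(\cL q-\frac14\det\dot h)$ is a continuous function on $\cZ$ independent of $\lambda$. By (b), there is an $\epsilon>0$ with $k_2\ge\epsilon\lambda-C$ on $\cZ$. Therefore, on all of $\cS$,
$$k_2\ge\epsilon\lambda-C-C_\lambda\rho .$$

The flow of $V$ permutes the flat surfaces, so $\dot h$ is also Codazzi on them. Thus for $i,j,k\le2$ the first term in \eqref{mix} does not contribute to $R'$. Using $e_j\ell=-\ell^2e_j(\ell_0^{-1})$, we find
$$\ell^{-1}R'_{ijk0}=\tfrac12B^{mn}(C'_{ikm}\Omega_{jn}-C'_{jkm}\Omega_{in})+\tfrac14\big(\dot h_{ik}\,e_j(\ell_0^{-1})-\dot h_{jk}\,e_i(\ell_0^{-1})\big).$$
This is again independent of $\lambda$, and hence bounded by $C$ on $\cZ$.

For arbitrary $(\alpha,\beta)\in\cS$,
\begin{align*}
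k_1=R'(X_0,Y_0,Y_0,X_0)&+2\alpha(V)\,\ell^{-1}R'(V,Y_0,Y_0,X_0)\\
&+2\beta(V)\,\ell^{-1}R'(X_0,V,Y_0,X_0)+\cdots,
\end{align*}
where the omitted terms are quadratic in $\alpha(V),\beta(V)$. The first term is a smooth function on $\cS$ which is independent of $\lambda$ and vanishes on $\cZ$. Moreover $|\alpha(V)|,|\beta(V)|\le C\rho$. Comparing with a nearest point of $\cZ$ gives
$$|k_1|\le C\rho+C_\lambda\rho^2 .$$

Altogether, for small $\tau>0$,
$$R(X,Y,Y,X)\ge(c_0-C_\lambda\tau)\rho^2-(C+C_\lambda\tau)\rho\tau+(\epsilon\lambda-C-C_\lambda\tau)\tau^2 .$$
Fix $\lambda$ with $4c_0(\epsilon\lambda-C)>C^2$. Then the right hand side is positive for all $\rho\geq 0$ once $\tau$ is small enough.
\end{proof}

We return to $L$ and set $\Gamma=\Gamma_1\times\Gamma_2$. By Lemma \ref{flats}, the hypotheses on $g$ and $V$ hold, and it suffices to verify (a) and (b) for the components of $h$ and $q$ on $G\times J$. The next lemma provides the averages of $h$ over the tori. It is the step in which the group $\Gamma$ enters.

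\begin{lem}\label{funk}
There are smooth $\Gamma$ invariant complex valued functions $\Psi$ on $G$ and $\Psi_\pm$ on $G/K_\pm$ such that $\overline{\Psi_-}=\overline{\Psi_+}=\Psi$ and $\dot\Psi$ vanishes nowhere. Here the bar is the average along $\partial_s$.
\end{lem}

\begin{proof}
Choose a positive multiple $m$ of $4|\Gamma_2|$, and set $l_0=m(|a|+|b|)/2$. We first construct a nowhere vanishing $\Gamma_1$ invariant function $\psi$ on $\Sph^2$ which is a finite sum of spherical harmonics of even degrees $l\ge l_0$.

Since $\dim\Gamma_1\le1$, the group generated by $\Gamma_1$ and the antipodal map is not transitive on $\Sph^2$. It therefore leaves invariant a real polynomial $P$ which is not constant on $\Sph^2$. The critical set of $P|_{\Sph^2}$ has measure zero, so $P$ pushes smooth densities forward to absolutely continuous measures. By the Riemann--Lebesgue lemma,
$$\int_{\Sph^2}e^{iNP}\,v\longrightarrow0\quad\text{as } N\to\infty$$
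for every spherical harmonic $v$.

Fix $N$ so large that the sum of the harmonic components of $e^{iNP}$ of degree less than $l_0$ is everywhere smaller than $1/3$ in modulus. The harmonic expansion of the smooth function $e^{iNP}$ converges uniformly. We can thus also discard a tail which is smaller than $1/3$. Let $\psi$ be what remains. Then $|\psi|\ge1/3$, and all components of $\psi$ are $\Gamma_1$ invariant and of even degree.

Now set
$$\Psi(u,z)=z^m\,\psi(uk\bar u).$$
This function is $\Gamma$ invariant, and $\dot\Psi=im\Psi$ has no zeros.

To find $\Psi_-$, we may treat each component of $\psi$ separately. So assume that $\psi$ has even degree $l\ge l_0$. The integer $r=m(a+b)/2$ is even and $|r|\le l$. Let $v$ be the standard spherical harmonic of degree $l$ and order $r$ about the axis $i$, so that
$$v(e^{i\theta}ne^{-i\theta})=e^{im(a+b)\theta}v(n).$$
The point $k$ lies on the equator of this axis. The associated Legendre function satisfies $P_l^{|r|}(0)\neq0$ because $l-r$ is even. Hence $v(k)\ne0$, and we can define
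$$\Psi_-(u,z)=\frac{2l+1}{4\pi\,v(k)}\;z^m\int_{\Sph^2}\psi(un\bar u)\,v(n)\,dn .$$
This function is left invariant under $\Gamma$, and right invariant under $K_-$ by the choice of $v$.

Averaging along $\partial_s$ replaces $v$ by its average under the rotations about $k$, which is $v(k)P_l(\ml n,k\mr)$. The reproducing property of the Legendre polynomial $P_l$ then gives $\overline{\Psi_-}=\Psi$. For $\Psi_+$ we use the axis $j$ and $r=m(a-b)/2$.
\end{proof}

For a function $f$ on $G\times J$, we define its two moments to be the functions
$$\int_J(t_+-t)\,\bar f\,dt\qquad\text{and}\qquad\int_J(t-t_-)\,\bar f\,dt$$
on $G$.

\begin{lem}\label{first}
There is a $\Gamma$ invariant symmetric tensor $h$ on $L$ with $h(V,\cdot)=0$, which is Codazzi on the tori $F_\gamma$, and for which both moments of $-\det\dot h$ are positive.
\end{lem}

\begin{proof}
Write $\Psi=U+iW$ and $\Psi_\pm=U_\pm+iW_\pm$ in real and imaginary parts. Choose smooth functions $\chi_\pm$ on $J$ which equal $1$ near $t_\pm$ and $0$ near the other endpoint. Choose also a nonzero function $\chi\ge0$ supported in $(t_-,t_+)$. For $0<\delta<1$, set
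$$\sigma=\sum_\pm\chi_\pm\cdot\Big(\delta\,I^2(U_\pm-U)+(t-t_\pm)\,I(W_\pm-W)\Big)$$
and
$$h_{11}=\delta\,U+\sigma_{ss},\qquad h_{12}=W+\sigma_{st},\qquad h_{22}=-\delta^{-1}\chi\,U+\sigma_{tt}.$$
The Codazzi equations hold, since $U$ and $W$ do not depend on $s$ or $t$. Near $t_\pm$ we have
$$h_{11}=\delta\,U_\pm+(t-t_\pm)\,\partial_sW_\pm,\qquad h_{12}=W_\pm,\qquad h_{22}=0 .$$
By Lemma \ref{smooth}, these are the components of a smooth $\Gamma$ invariant tensor.

Since $\bar\sigma=0$, the terms of $\det\dot h$ which are linear in $\sigma$ have average zero. Integrating by parts in $s$, we obtain
$$\overline{-\det\dot h}=\dot W^2+\chi\,\dot U^2+\overline{\dot\sigma_{st}^2-\dot\sigma_{ss}\dot\sigma_{tt}}=\dot W^2+\chi\,\dot U^2+\tfrac12\partial_t^2E,\qquad E=\overline{\dot\sigma_s^2}.$$
At the endpoints, $\dot\sigma_s=O(\delta)$ and $\dot\sigma_{st}=O(1)$, so $E$ and $\partial_tE$ are $O(\delta)$ there. The moments of $\partial_t^2E$ consist only of these boundary terms. Hence both moments of $-\det\dot h$ are at least $c_1|\dot\Psi|^2-O(\delta)$, with $c_1>0$ independent of $\delta$. They are positive for small $\delta$, since $\dot\Psi$ has no zeros.
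\end{proof}

\begin{lem}\label{second}
Let $f$ be a smooth function on $G\times J$, invariant under $\Gamma$ and $H$, whose moments are both positive. Then there is a $\Gamma$ invariant symmetric tensor $q$ on $L$ with $q(V,\cdot)=0$ and $\cL q+f>0$.
\end{lem}

\begin{proof}
Choose a smooth function $\phi$ on $J$ which equals $(t-t_\pm)^2$ near $t_\pm$, and a constant $C>\max|f|$. By Lemma \ref{smooth}, there is an invariant tensor $q^0$ with $q^0_{11}=-C\phi$ and $q^0_{12}=q^0_{22}=0$. The function
$$f_1=f+\cL q^0=f+\tfrac12C\,\partial_t^2\phi$$
is positive near $t_\pm$. It has the same moments as $f$, since $\phi$ and $\partial_t\phi$ vanish at the endpoints.

We next find a positive function $f_2$ which agrees with $f_1$ near $t_\pm$ and has the same moments. The pairs of moments of $f_1$ form a compact subset of the open positive quadrant of $\R^2$. Choose bump functions $\phi_\pm\ge0$ supported in $(t_-,t_+)$ and concentrated near $t_\pm$. If they are concentrated enough, this compact set lies in the open cone spanned by their pairs of moments.

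Let $0\le\eta\le1$ be a function of $t$ which equals $1$ near $t_\pm$ and is supported within distance $\epsilon$ of these points. For small $\epsilon$, the function $\eta f_1+\epsilon(1-\eta)$ is positive and its moments are $O(\epsilon)$. Thus there are unique smooth positive functions $c_\pm$ on $G$, constant along $\partial_s$, for which
$$f_2=\eta f_1+\epsilon(1-\eta)+c_-\phi_-+c_+\phi_+$$
has the same moments as $f_1$. By uniqueness they are invariant under $\Gamma$ and $H$.

The difference $d=f_2-f_1$ vanishes near $t_\pm$, and its moments are zero. Hence the functions
$$q^1_{11}=-2\int_{t_-}^t(t-r)\,\bar d(r)\,dr,\qquad q^1_{12}=0,\qquad q^1_{22}=-2I^2(d-\bar d)$$
vanish near $t_\pm$. By Lemma \ref{smooth} they define an invariant tensor $q^1$, and $\cL q^1=d$. For $q=q^0+q^1$ we obtain $\cL q+f=f_2>0$.
\end{proof}

To prove the Theorem, take $h$ from Lemma \ref{first}, and apply Lemma \ref{second} to $f=-\frac14\det\dot h$ to obtain $q$. By Lemma \ref{criterion}, the metric $g_{\lambda,\tau}$ has positive curvature for suitable $\lambda$ and $\tau$. It is $\Gamma$ invariant, because $g_\lambda$, $h$ and $q$ are. Finally, a finite subgroup of $G$ is contained in the product of its two projections. \qed

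\smallskip

For part (a) of the Corollary, take $a=b=1$. Then $L\simeq\Sph^2\times\Sph^3$, and $G/H=\SO(3)\times\S^1$ acts effectively. Apply the Theorem to a circle $\Gamma_1$ and $\Gamma_2=\Z_m$.

For part (b), a closed positively curved $3$-manifold is a spherical space form \cite{Ha}. Its fundamental group is therefore isomorphic to a finite subgroup $\Lambda\subset\U(2)$ which acts freely on $\Sph^3$, see \cite[\S4]{Sc}. Identify $\S^3$ with $\SU(2)$. Let $\tilde\Lambda\subset G$ be the preimage of $\Lambda$ under the double cover $(u,z)\mapsto z^{-1}u$.

Take $b=1$, and let $a$ be a nonzero multiple of $|\tilde\Lambda|$. Then $L\simeq\Sph^2\times\Sph^3$, and $H=\{\pm(1,1)\}$ is the kernel of the double cover, so $\Lambda$ acts on $L$. An element of $\tilde\Lambda$ with a fixed point is conjugate to some $(e^{i\theta},e^{i(a\pm1)\theta})$. Its order divides $a$, so $e^{ia\theta}=1$. Its image in $\U(2)$ thus has the eigenvalue $1$, and hence is trivial. It follows that $\Lambda$ acts freely on $L$, and by the Theorem $L/\Lambda$ has a metric of positive curvature. \qed

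\bigskip

\begin{rems*}
(a) Lemma \ref{criterion} is not restricted to dimension five. Suppose that $\sec\ge c_0\rho^2$ and that $V$ generates a free isometric circle action. Suppose also that the planes of zero curvature are the tangent planes of the pairwise disjoint translates $e^{i\varphi}F$ of one embedded totally geodesic flat torus $F$ orthogonal to $V$. Then we may take $q=0$, and for $h$ any extension of $\operatorname{Re}\big(e^{i\varphi}(ds+i\,dt)^2\big)$ which annihilates $V$. Hence such a manifold admits positive curvature.

(b) The groups in part (b) of the Corollary have only cyclic abelian subgroups. The Theorem does not decide whether Chern's conjecture on abelian subgroups of the fundamental group, which fails in dimension seven \cite{Sh}, holds in dimension five.

(c) By Rong's theorem, one cannot allow $\Gamma_2=\S^1$ when $\dim\Gamma_1\geq1$. Our argument needs both subgroups to be proper: the deformation has to vary along the fibers, and the phase $P$ in Lemma \ref{funk} has to be nonconstant.
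\end{rems*}

\bigskip

\begin{thebibliography}{GVWZ}

\bibitem[BH]{BH} S. Brendle and P.-K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, preprint, 2026.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973), 623--628.

\bibitem[FR]{FR} F. Fang and X. Rong, \emph{Positively curved manifolds with maximal discrete symmetry rank}, Amer. J. Math. 126 (2004), 227--245.

\bibitem[GS]{GS} K. Grove and C. Searle, \emph{Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra 91 (1994), 137--142.

\bibitem[GVWZ]{GVWZ} K. Grove, L. Verdiani, B. Wilking and W. Ziller, \emph{Non-negative curvature obstructions in cohomogeneity one and the Kervaire spheres}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 5 (2006), 159--170.

\bibitem[GWZ]{GWZ} K. Grove, B. Wilking and W. Ziller, \emph{Positively curved cohomogeneity one manifolds and 3-Sasakian geometry}, J. Differential Geom. 78 (2008), 33--111.

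\bibitem[GFL]{GFL} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, preprint, 2026.

\bibitem[Ha]{Ha} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.

\bibitem[Mu]{Mu} M. M\"uter, \emph{Kr\"ummungserh\"ohende Deformationen mittels Gruppenaktionen}, Ph.D. thesis, M\"unster, 1987.

\bibitem[Ot]{Ot} S. S. Ottenburger, \emph{Geometric deformations and topology in positive sectional curvature}, arXiv:2612.13073.

\bibitem[Ro]{Ro} X. Rong, \emph{Positively curved manifolds with almost maximal symmetry rank}, Geom. Dedicata 95 (2002), 157--182.

\bibitem[Sc]{Sc} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983), 401--487.

\bibitem[Sh]{Sh} K. Shankar, \emph{On the fundamental groups of positively curved manifolds}, J. Differential Geom. 49 (1998), 179--182.

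\bibitem[VZ]{VZ} L. Verdiani and W. Ziller, \emph{Seven dimensional cohomogeneity one manifolds with nonnegative curvature}, arXiv:1705.09032.

\bibitem[WZ]{WZ} M. Wang and W. Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. 31 (1990), 215--248.

\bibitem[Wo]{Wo} J. A. Wolf, \emph{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.

\end{thebibliography}

\end{document}
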